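\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\pto{\overset{\mathrm{p}}{\to}}
\newcommand\tb{t_{\mathrm{b}}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\ddt{\frac{\mathrm{d}}{\mathrm{d}t}}

\begin{document}
\title{Critical exponents of Achlioptas processes:\\ the sum rule and the product rule}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sum rule and the product rule are the standard examples of `explosive
percolation': of two random candidate edges, one adds the edge whose ends lie in
components with the smaller sum, or product, of sizes. Both phase transitions are
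known to be continuous. We prove that the sum rule nevertheless has the critical
exponents of a discontinuous transition, namely $\beta=0$, $\gamma=1$ and
$\delta=\infty$, contrary to numerical estimates. Moreover, its largest component
grows from $\sqrt n$ to $n^{1-o(1)}$ vertices in $n^{1/2+o(1)}$ steps, which is
essentially as fast as possible.

For the product rule we bound the density of the giant component at distance
$\eps$ from the threshold between two powers of $\eps$ with exponents in $(0,1)$.
So the sum rule, the product rule and the Erd\H os--R\'enyi process lie in three
different universality classes. We also show that for the product rule $\beta$
exists if and only if $\delta$ does, that then $\delta=2+1/\beta$, and that
Widom's scaling relation cannot hold.
\end{abstract}

\section{Introduction}
The giant component of the Erd\H os--R\'enyi random graph process on $n$ vertices
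is born after about $n/2$ steps, and at first it grows linearly: $\eps n$ steps
later it has roughly $4\eps n$ vertices. In 2000 Achlioptas asked what changes
when two random edges are offered in each step and a rule decides which one to
keep. For \emph{bounded-size} rules, which look only at component sizes and
cannot distinguish those above a fixed cut-off, the answer is now known. The work
of Spencer and Wormald~\cite{SW}, Janson and Spencer~\cite{JS}, Bhamidi,
Budhiraja and Wang~\cite{BBW} and Riordan and Warnke~\cite{RWbsr} shows that such
a rule can move the transition, but cannot change its critical exponents.

The best known rules without a cut-off are the \emph{sum rule} and Bollob\'as's
\emph{product rule}. They keep the edge for which the sum, respectively the
product, of the two component sizes is smaller. Simulations led Achlioptas,
D'Souza and Spencer~\cite{ADS} to conjecture that such rules are `explosive': the
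largest component should pass from $\sqrt n$ to $n/2$ vertices in $o(n)$ steps.
Riordan and Warnke~\cite{RWcont} disproved this for every Achlioptas process.
They went on to relate these processes to an infinite system of differential
equations~\cite{RWde}, and to prove convergence of the component size
distribution up to the time $\tb$ at which its mean diverges~\cite{RWsub}.

These results leave open how abrupt the transitions really are. For the product
rule, Riordan and Warnke~\cite{RWbsr} predicted that the giant has density about
$c\eps^\beta$ at distance $\eps$ from the threshold, for some $0<\beta<1$.
Grassberger, Christensen, Bizhani, Son and Paczuski~\cite{GCBSP} measured
$\beta\approx0.086$. The sum rule has also been believed to obey a power law.
Simulations have been used to argue both that its exponents are those of the
product rule~\cite{SH} and that they are different~\cite{LWD}. For some simpler
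rules, relations between exponents were derived from a scaling hypothesis by da
Costa, Dorogovtsev, Goltsev and Mendes~\cite{dCDGM} and by Hoagland and
Durrett~\cite{HD}. We know of no earlier proof that $\beta$ differs from its
Erd\H os--R\'enyi value for either the sum rule or the product rule.

\subsection{Main results}
Let $L_1(m)$ be the size of the largest component after $m$ steps, and $N_k(m)$
the number of vertices in components of size $k$. We write \emph{whp} for `with
probability tending to $1$ as $n\to\infty$', and omit the rounding of step
numbers. For $t\le\tb$ the limits $\rho_k(t)$ of $N_k(tn)/n$ exist and sum to $1$
(see Theorem~\ref{thm:RW}). Define the \emph{susceptibility} and the
\emph{critical tail} by
\[
 \chi(t)=\sum_{k\ge1}k\rho_k(t)
 \qquad\text{and}\qquad
 \pi(x)=\sum_{k\ge x}\rho_k(\tb).
\]
We shall not need convergence beyond $\tb$. Instead we set
\begin{align*}
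 \rho^-(t)&=\sup\{r: L_1(tn)\ge rn\text{ whp}\},\\
 \rho^+(t)&=\inf\{r: L_1(tn)\le rn\text{ whp}\}.
\end{align*}
The \emph{critical exponents} $\beta$, $\gamma$ and $\delta$, when they exist,
are defined by
\[
 \rho^\pm(\tb+\eps)=\eps^{\beta+o(1)},\qquad
 \chi(\tb-\eps)=\eps^{-\gamma+o(1)},\qquad
 \pi(k)=k^{-1/\delta+o(1)}
\]
as $\eps\searrow0$ and $k\to\infty$, where the first relation is required for
both signs. The Erd\H os--R\'enyi values are $\beta=\gamma=1$ and $\delta=2$.

Our first result determines all three exponents for the sum rule. Put
\[
 \Lambda(x)=\exp\bigl((\log x)^{2/3}\bigr),
\]
so that every fixed power of $\Lambda(x)$ is $x^{o(1)}$.

\begin{theorem}\label{thm:sum}
For the sum rule there is a constant $C$ such that, for all sufficiently small
$\eps>0$ and all sufficiently large $k$,
\[
 \rho^-(\tb+\eps)\ge\Lambda(1/\eps)^{-C},\qquad
 \pi(k)\ge\Lambda(k)^{-C},\qquad
 \frac1{12\eps}\le\chi(\tb-\eps)\le\frac{\Lambda(1/\eps)^{C}}{\eps}.
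\]
In particular $\beta=0$, $\gamma=1$ and $\delta=\infty$.
\end{theorem}

So the transition is continuous, but not H\"older continuous of any order. In
fact, for the sum rule the explosive percolation conjecture fails only by a
factor $n^{o(1)}$ in the size of the component.

\begin{theorem}\label{thm:window}
For the sum rule, let $m^*$ be the first step at which $L_1>\sqrt n$. There is a
constant $C$ such that whp
\[
 L_1\bigl(m^*+\Lambda(n)^C\sqrt n\bigr)\ge n\,\Lambda(n)^{-C}.
\]
\end{theorem}

Up to factors $n^{o(1)}$ nothing can be faster, since any process adding one edge
per step has $L_1(m^*+i)\le2(i+1)\sqrt n$. The product rule behaves quite
differently.

\begin{theorem}\label{thm:prod}
For the product rule there are constants $0<\beta_0\le\beta_1<1$,
$0<\theta_0\le\theta_1<1/3$ and $1<\gamma_0\le\gamma_1<\infty$ such that, for all
sufficiently small $\eps>0$ and all sufficiently large $k$,
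\begin{gather*}
 \eps^{\beta_1}\le\rho^-(\tb+\eps)\le\rho^+(\tb+\eps)\le\eps^{\beta_0},\\
 k^{-\theta_1}\le\pi(k)\le k^{-\theta_0},\qquad
 \eps^{-\gamma_0}\le\chi(\tb-\eps)\le\eps^{-\gamma_1}.
\end{gather*}
\end{theorem}

Thus none of the three exponents can take either its Erd\H os--R\'enyi value or
its value for the sum rule. Our last result relates them to each other.

\begin{theorem}\label{thm:scaling}
For the product rule, $\beta$ exists if and only if $\delta$ exists. In that case
\[
 \delta=2+\frac1\beta
 \qquad\text{and}\qquad
 \chi(\tb-\eps)\ge\eps^{-(1+\beta)/(1-\beta)+o(1)}.
\]
\end{theorem}

The usual scaling hypothesis has the same cut-off exponent on both sides of the
threshold, and implies Widom's relation $\gamma=\beta(\delta-1)$; see,
e.g.,~\cite{HD}. This cannot be right for the product rule: if the exponents
exist at all, then
\[
 \gamma\ge\frac{1+\beta}{1-\beta}>1+\beta=\beta(\delta-1).
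\]

Theorems~\ref{thm:prod} and~\ref{thm:scaling} are analogous to the strict
inequalities of Kesten and Zhang~\cite{KZ} and the scaling relations of
Kesten~\cite{Kesten} in planar percolation. They confirm the prediction
of~\cite{RWbsr} in the form of two-sided bounds. We do not prove that $\beta$
exists for the product rule, and our $\beta_0$ and $\beta_1$ are far apart. Nor
do we claim that the power $2/3$ in $\Lambda$ is optimal.

In our notation, Li, Wang and Deng~\cite{LWD} estimate $1/\delta\approx0.070$ for
the product rule, which by Theorem~\ref{thm:scaling} would give
$\beta\approx0.081$. For the sum rule they estimate $1/\delta\approx0.038$. By
Theorem~\ref{thm:sum} this is not the asymptotic value, although our bounds only
take effect far beyond the range of simulations.

Section~\ref{sec:def} collects the facts common to both rules.
Theorems~\ref{thm:sum} and~\ref{thm:window} are proved in Section~\ref{sec:sum},
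and Theorems~\ref{thm:prod} and~\ref{thm:scaling} in Section~\ref{sec:prod}.

\section{Preliminaries and notation}\label{sec:def}
The process $(G(m))_{m\ge0}$ starts from the empty graph on $[n]$. In each step
four independent uniform vertices $v_1,\dots,v_4$ are drawn; let $c_1,\dots,c_4$
be the sizes of their components. The sum rule adds $v_1v_2$ if
$c_1+c_2\le c_3+c_4$, and $v_3v_4$ otherwise. The product rule compares $c_1c_2$
with $c_3c_4$ in the same way. Loops and repeated edges are allowed. (If they are
never offered, then the law of the first $O(n)$ steps has bounded density with
respect to ours, so all whp statements carry over.)

When a graph is given, $X$ and $Y$ denote the sizes of the components of two
independent uniform vertices, and $T(x)=\Pr(X\ge x)$. Under $\Pr_t$ and $\E_t$
they are instead independent with law $(\rho_k(t))_{k\ge1}$, and
$T_t(x)=\Pr_t(X\ge x)$. Thus $\pi=T_{\tb}$. Since components only grow, $T_t(x)$
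is non-decreasing in $t$. We write $x_+=\max\{x,0\}$, and use $c$ and $C$ for
positive constants that may change from line to line.

\subsection{The differential equations up to time $\tb$}
We rely on one earlier result. It is the case $\ell=4$ of Theorem~1
of~\cite{RWsub} together with the remarks following it there.

\begin{theorem}[Riordan and Warnke]\label{thm:RW}
For each of the two rules there are $\tb\in(0,1]$ and continuous functions
$\rho_k:[0,\tb]\to[0,1]$ such that $\sum_k\rho_k(t)=1$ and
$N_k(tn)/n\pto\rho_k(t)$ for all $k\ge1$ and $t\le\tb$. For every $t<\tb$, the
numbers $\rho_k(t')$ decay exponentially in $k$, uniformly in $t'\le t$; whp
$L_1(tn)=O(\log n)$; and $\chi(t)\ge1/(12(\tb-t))$.
\end{theorem}

For the product rule we use the differential equations of~\cite{RWde} in the
following form. Let $h_t(x,y)=\Pr_t(XY>xy)+\frac12\Pr_t(XY=xy)$, so that the
selected pair of sizes has law $2h_t(x,y)\rho_x(t)\rho_y(t)$. Then for $t<\tb$
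and every $F$ of polynomial growth,
\begin{equation}\label{eq:DE}
 \ddt\E_tF(X)=4\,\E_t\bigl[h_t(X,Y)\,X\,\bigl(F(X+Y)-F(X)\bigr)\bigr].
\end{equation}
To see this, first let $F$ be the indicator of $\{k\}$. The right-hand side is
then a bounded function of the law of $X$, continuous in total variation.
Evaluated in $G(m)$, it is within $O(k^2/n)$ of the conditional expected change
of $N_k$. Summing over $m$, taking expectations and letting $n\to\infty$ gives
\eqref{eq:DE} in integrated form. Exponential decay lets us sum over $k$ to
obtain the general case.

\subsection{Merging large components}
The next lemma is a variant of Lemma~4 of~\cite{RWcont}, and has the same proof.

\begin{lemma}\label{lem:merge}
Run either rule from a graph with at least $an$ vertices in components of size at
least $k$, where $a>0$ and $k\ge1$. With probability at least $1-e^{-an/(40k)}$,
after $\lceil5n/(ka^3)\rceil$ steps we have $L_1\ge an/2$.
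\end{lemma}
\begin{proof}
Let $W$ be the set of vertices initially in components of size at least $k$, and
write $|W|=wn$. At most $wn/k$ components meet $W$. While $L_1<an/2$, with
probability at least $w^4/4$ each of the two offered edges joins vertices of $W$
in different components. In this case the number of components meeting $W$ drops.
The corresponding binomial variable has mean at least $5wn/(4k)$, so the result
follows from Chernoff's bound.
\end{proof}

Let $t<\tb$ and $0<a<T_t(k)$. Lemma~\ref{lem:merge} produces a component of
linear size by time $t+5/(ka^3)$, so this time is at least $\tb$. Hence, for both
rules,
\begin{equation}\label{eq:tail}
 T_t(x)\le\Bigl(\frac5{(\tb-t)x}\Bigr)^{1/3}\qquad\text{for all $t<\tb$ and $x>0$.}
\end{equation}

\section{The sum rule}\label{sec:sum}
We first describe the idea informally. The sum rule can create a component of
size $z$ only when the \emph{rejected} pair has total size at least $z$. This
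typically requires that a component of size about $z$ already exists. So $T(z)$
grows from a tiny value at a rate proportional to itself, and there is a long
wait before each new scale is reached. During this wait the smaller components
merge freely and catch up. Only a vanishing proportion of the mass is therefore
left behind at each scale, whereas a power law would need a fixed proportion.

To make this precise we use a maximum principle. We compare $T(z)$ with a high
power of a smoothed tail $\alpha(z)$, which also sees the components that are
catching up. Let
\[
 f(x)=1-(1-4x)_+^3
 \qquad\text{and}\qquad
 \alpha(z)=\E f(X/z),
\]
and write $\alpha_t(z)=\E_tf(X/z)$ for the limiting version. On $[0,\infty)$ the
function $f$ is concave and non-decreasing, and
$\min\{4x,1\}\le f(x)\le\min\{12x,1\}$. In particular
\begin{equation}\label{eq:alphaT}
 \alpha(z)\le 12k/z+T(k)\qquad\text{for all $k>0$.}
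\end{equation}

\subsection{Proof of Theorems~\ref{thm:sum} and~\ref{thm:window}}
Given a large real number $p$, set
\[
 b=16/\sqrt p,\qquad \xi=e^{-p}n^{-b},\qquad Z=\xi^3\sqrt n,\qquad
 B(z)=\bigl(e^pz^b\alpha(z)\bigr)^p.
\]
Since $1/p\le b$, for $z\le Z$ we have
\begin{equation}\label{eq:alphaxi}
 B(z)>n^{-1/2}\quad\Longrightarrow\quad\alpha(z)\ge\xi.
\end{equation}
Both theorems follow from the next lemma, which is proved in
Section~\ref{sec:barrier}.

\begin{lemma}\label{lem:barrier}
There is a constant $p_0$ with the following property. If
$p_0\le p=p(n)\le(\log n)^{2/3}$, then whp all graphs $G(m)$, $m\le5n$, produced
by the sum rule satisfy
\begin{equation}\label{eq:barrier}
 T(z)\le\max\{n^{-1/2},B(z)\}\qquad\text{for all integers $1\le z\le Z$.}
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Take $p=(\log n)^{2/3}$, so that $\xi=\Lambda(n)^{-17}$, and let
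$z=\lfloor Z\rfloor$. Lemma~\ref{lem:merge} with $a=k=1$ shows that whp
$m^*\le5n$, so whp $G(m^*)$ satisfies~\eqref{eq:barrier}. In this graph
$T(z)\ge L_1/n>n^{-1/2}$. Hence $B(z)>n^{-1/2}$, and $\alpha(z)\ge\xi$
by~\eqref{eq:alphaxi}. By~\eqref{eq:alphaT} we get $T(k)\ge\xi/2$ for
$k=\xi z/24$. Now apply Lemma~\ref{lem:merge} to $G(m^*)$: after
$O(\xi^{-7}\sqrt n)$ further steps, whp $L_1\ge\xi n/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Fix $t<\tb$ and an integer $z\ge z_0$, where $z_0$ is a large constant
independent of $t$. Apply Lemma~\ref{lem:barrier} with the constant value
$p=(\log z)^{2/3}$. Letting $n\to\infty$ gives
$T_t(z)\le(\Lambda(z)^{17}\alpha_t(z))^p$. Writing $\omega(z)=\Lambda(z)^{-34}$,
we deduce that
\begin{equation}\label{eq:square}
 \alpha_t(z)\le\omega(z)\quad\Longrightarrow\quad
 T_t(z)\le\alpha_t(z)^{p/2}\le\alpha_t(z)^2.
\end{equation}

Let $M=24^3$. We may assume that $\omega(z)\le M^{-2/3}/2$ and
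$\omega(Mz)\ge M^{-2/3}\omega(z)$ for all $z\ge z_0$. If
$\alpha_t(z)\le\omega(z)$, then
\[
 \alpha_t(Mz)\le\frac{12}M\E_t[X/z;\,X<z]+T_t(z)
 \le\frac{12}M\alpha_t(z)+\alpha_t(z)^2\le M^{-2/3}\alpha_t(z),
\]
which is at most $\omega(Mz)$. By induction and~\eqref{eq:square} it follows that
$T_t(M^iz)\le M^{-4i/3}$ for all $i\ge0$. Since
$\chi(t)=\int_0^\infty T_t(x)\dd x$, we conclude that
\begin{equation}\label{eq:criterion}
 \alpha_t(z)\le\omega(z)\quad\Longrightarrow\quad\chi(t)\le Cz,
\end{equation}
where $C$ is an absolute constant.

As $\chi(t)\to\infty$ when $t\nearrow\tb$, this forces
$\alpha_{\tb}(z)\ge\omega(z)$ for every integer $z\ge z_0$.
By~\eqref{eq:alphaT} with $z=k^2$, for large $k$ we obtain
\[
 \pi(k)\ge\omega(k^2)-12/k\ge\Lambda(k)^{-C}.
\]
Next apply Lemma~\ref{lem:merge} at step $\tb n$ with $k=\lceil\eps^{-2}\rceil$
and $a=\pi(k)/2$. For small $\eps$ we have $5/(ka^3)<\eps$, so
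$\rho^-(\tb+\eps)\ge\pi(k)/4\ge\Lambda(1/\eps)^{-C}$.

Finally, let $t=\tb-\eps$. By~\eqref{eq:tail},
\[
 \alpha_t(z)\le\frac{12}z\int_0^zT_t(x)\dd x\le C(\eps z)^{-1/3}.
\]
Take $z=\lceil\Lambda(1/\eps)^{300}/\eps\rceil$. For small $\eps$ we have
$z\le\eps^{-2}$, and hence $\omega(z)\ge\Lambda(1/\eps)^{-68}\ge\alpha_t(z)$. So
\eqref{eq:criterion} gives the upper bound on $\chi$. The lower bound is part of
Theorem~\ref{thm:RW}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:barrier}}\label{sec:barrier}
Throughout we take $p_0$ and $n$ large. In particular, $\xi\le e^{-p}$ and
$(2/e)^p$ are much smaller than $b^3$. Put $q=bp=16\sqrt p$, so that $bq=256$.

Given a graph and an integer $1\le z\le Z$, we abbreviate
\[
 \alpha=\alpha(z),\qquad\tau=T(z/2),\qquad
 \nu=\E\Bigl[\frac Xz\Bigl(1-\frac{4X}z\Bigr)_+^2\Bigr],\qquad
 P=\frac{12p\nu}\alpha.
\]
Note that $\tau\le\alpha$. The function $s\mapsto\E f(sX/z)$ is concave, vanishes
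at $0$, and has value $\alpha$ and derivative $12\nu$ at $s=1$. Hence $P\le p$,
and $\alpha(z(1-y))\le\alpha+12\nu y/(1-y)$ for $0\le y\le1/2$. It follows that
\begin{equation}\label{eq:Bratio}
 \frac{B(z(1-y))}{B(z)}\le
 \min\Bigl\{\exp\Bigl(\frac{Py}{1-y}-qy\Bigr),\ (1-y)^{-p}\Bigr\}.
\end{equation}

The heart of the proof is the following one-step estimate. It says that when
$T(z)$ is close to $B(z)$, the latter has the larger relative drift. We write
$\Delta$ for the change in the next step.

\begin{claim}\label{cl:drift}
Suppose that the current graph satisfies~\eqref{eq:barrier}, and that
$B(z)>4n^{-1/2}$ and $T(z)\ge e^{-\xi}B(z)$. Let $U=\Delta T(z)/T(z)$ and
$V=p\,\Delta\alpha/\alpha$. Then $0\le U\le2\xi^3$ and $0\le V\le\xi^3$, and,
conditionally on the current graph,
\[
 \E U\le(1-b/6)\,\E V.
\]
\end{claim}
\begin{proof}
From~\eqref{eq:alphaxi} and $B(z)\le e^\xi$ we get $\xi\le\alpha\le2e^{-p}$. As
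$\alpha\ge f(1/z)$, this implies $z\ge16$. In one step $nT(z)$ increases by at
most $2z$, and $n\alpha$ by at most $z/2$. Since $nT(z)>\sqrt n$, this gives
$U\le2\xi^3$ and $V\le p\xi^2n^{-1/2}\le\xi^3$.

Let $0\le y\le1/2$ be such that $yz$ is an integer. Then
$T(z(1-y))\ge T(z)>n^{-1/2}$, so $T(z(1-y))\le B(z(1-y))$
by~\eqref{eq:barrier}. Using~\eqref{eq:Bratio},
\begin{equation}\label{eq:Tratio}
 1\le\frac{T(z(1-y))}{T(z)}\le
 e^\xi\min\Bigl\{\exp\Bigl(\frac{Py}{1-y}-qy\Bigr),\ (1-y)^{-p}\Bigr\}.
\end{equation}
Choosing such a $y$ in $[1/16,1/8]$ shows that $P\ge\frac78(q-16\xi)$. Therefore
\begin{equation}\label{eq:Plarge}
 P\ge3q/4,\qquad\text{or equivalently}\qquad\nu\ge b\alpha/16.
\end{equation}

\emph{The drift of $T(z)$.} A component can reach size $z$ in the next step only
if both offered pairs have sum at least $z$. There are four choices for the
offered vertex in this component, so
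\begin{equation}\label{eq:HJ}
 n\,\E\Delta T(z)\le4HJ,\qquad\text{where}\quad
 H=\Pr(X+Y\ge z),\quad J=\E[X;\,X<z\le X+Y].
\end{equation}
To bound $H$, note that
\[
 H\le2\,\E[T(z-Y);\,Y\le z/2]+\tau^2.
\]
For $y\le1/2$, convexity gives $(1-y)^{-p}\le1+2^{p+1}y\le1+2^pf(y)$. Moreover
$\tau=T(\lceil z/2\rceil)\le e^\xi2^pT(z)$ by~\eqref{eq:Tratio}, and
$\tau\le\alpha\le2e^{-p}$. So~\eqref{eq:Tratio} yields
\begin{equation}\label{eq:H}
 H\le2e^\xi(1+2^{p+1}\alpha)\,T(z)\le2(1+b/100)\,T(z).
\end{equation}

The event $Y>z/2$ contributes at most $\tau\,\E[X;\,X<z]\le z\tau\alpha$ to $J$.
Given $Y=yz\le z/2$, the contribution is at most
\[
 z\bigl(T(z-Y)-T(z)\bigr)\le z\tau\Bigl(1-\frac{T(z)}{T(z-Y)}\Bigr)
 \le z\tau\Bigl(\xi+\min\Bigl\{1,\frac{Py}{1-y}-qy\Bigr\}\Bigr),
\]
by~\eqref{eq:Tratio}. We claim that for all $0\le y\le1/2$,
\begin{equation}\label{eq:pointwise}
 \min\Bigl\{1,\frac{Py}{1-y}-qy\Bigr\}\le(P-q/2)\,y(1-4y)_+^2+2f(y).
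\end{equation}
Indeed, $P-q/2\ge P/3$ by~\eqref{eq:Plarge}. If $y\ge1/8$, then $2f(y)\ge1$. If
$y<1/8$ and $Py\ge12$, then the first term on the right is at least $Py/12\ge1$.
If $y<1/8$ and $Py<12$, then the left-hand side is at most $(P-q+24)y$ and the
right-hand side is at least $(P-q/2-96)y$, which suffices as $q\ge240$.

Taking expectations in~\eqref{eq:pointwise} and using $\xi\le\alpha$, we obtain
$J\le z\tau((P-q/2)\nu+4\alpha)$. By~\eqref{eq:Plarge} we have
$4\alpha\le64\nu/b=q\nu/4$. Since $q=bp\ge bP$, it follows that
$J\le(1-b/4)z\tau\nu P$. Together with~\eqref{eq:HJ} and~\eqref{eq:H}, this gives
\begin{equation}\label{eq:EU}
 n\,\E U\le(1-b/5)\cdot8z\tau\nu P.
\end{equation}

\emph{The drift of $\alpha$.} For $0\le x,y<1/4$ we have
$(1-4x-4y)_+\le(1-4x)(1-4y)$, and hence
\[
 f(x+y)-f(x)\ge(1-4x)^3\bigl(1-(1-4y)^3\bigr)\ge12(1-4x)^3\,y(1-4y).
\]
Taking $x=X/z$ and $y=Y/z$, the Cauchy--Schwarz inequality gives
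\[
 \E\bigl[x\bigl(f(x+y)-f(x)\bigr);\,x,y<\tfrac14\bigr]
 \ge12\,\E[x(1-4x)_+^3]\;\E[x(1-4x)_+]\ge12\nu^2.
\]
Pairs of vertices in the same component contribute at most $z/n$ to the
left-hand side.

Suppose that one offered edge joins distinct components of sizes $xz,yz<z/4$, and
that the other has an end in a component of size at least $z/2$. The latter
condition has probability $2\tau-\tau^2$. The former edge is then selected, and
$n\alpha$ increases by
\[
 zx\bigl(f(x+y)-f(x)\bigr)+zy\bigl(f(x+y)-f(y)\bigr).
\]
The two choices of edge give disjoint events, and $\alpha$ never decreases. Hence
\[
 n\,\E\Delta\alpha\ge4(2\tau-\tau^2)\,z\,(12\nu^2-z/n).
\]
Here $\tau/2\le b/100$. Also $\nu\ge b\xi/16$ by~\eqref{eq:Plarge}, so
$z/n\le\xi^3\le12\nu^2b/100$. Since $12p\nu^2/\alpha=\nu P$, we obtain
\[
 n\,\E V\ge(1-b/50)\cdot8z\tau\nu P.
\]
Comparing this with~\eqref{eq:EU} proves the claim.
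\end{proof}

We finish with a `critical interval' argument of the kind used for
self-correcting processes; see, e.g.,~\cite{BFL}. Subscripts now indicate the
step. Note that $B_m(z)$ is non-decreasing in $m$, and that~\eqref{eq:barrier}
always holds at $z=1$. Fix $2\le z\le Z$, so that $T_0(z)=0$. We bound the
probability that~\eqref{eq:barrier} first fails at some step $m_2\le5n$, and does
so at this $z$. Let $m_0\le\infty$ be the first step with
$B_{m_0}(z)>4n^{-1/2}$.

For $m<\min\{m_0,m_2\}$, \eqref{eq:barrier} and~\eqref{eq:Bratio} give
$T_m(z/2)\le2^{p+2}n^{-1/2}$. So $T(z)$ increases in the next step with
probability at most $(2T_m(z/2))^2\le4^{p+3}/n$. More than $\xi^{-3}/2$ increases
are needed to bring $T(z)$ above $n^{-1/2}$, and $\xi^{-3}\ge e^{3p}$ is much
larger than $5\cdot4^{p+3}$. By a binomial tail bound, outside an event of
probability $e^{-1/\xi}$ we therefore have
\[
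 T_m(z)\le n^{-1/2}\qquad\text{for all $m\le\min\{m_0,m_2,5n\}$.}
\]

Suppose that this holds and that the failure nevertheless occurs. Writing
$R_m=T_m(z)/B_m(z)$, we then have $m_0<m_2$, $R_{m_0}\le1/4$ and $R_{m_2}>1$. Let
$m_1>m_0$ be minimal such that $R_m\ge e^{-\xi}$ for all $m_1\le m\le m_2$. Then
\[
 R_{m_1}\le e^{-\xi}+\frac{2z}{4\sqrt n}\le e^{-\xi/2},
\]
and the hypotheses of Claim~\ref{cl:drift} hold for all $m_1\le m<m_2$.

Put $\lambda=\xi^{-2}$. Whenever these hypotheses hold, we have
$\lambda U\le2\xi$ and $\lambda V\le\xi$, so
\[
 \Bigl(\frac{R_{m+1}}{R_m}\Bigr)^\lambda
 =\frac{(1+U)^\lambda}{(1+V/p)^{p\lambda}}
 \le\frac{e^{\lambda U}}{1+\lambda V}
 \le1+(1+2\xi)\lambda U-(1-\xi)\lambda V.
\]
By the claim, the right-hand side has conditional expectation at most $1$. Thus
$R_m^\lambda$, started at any fixed step and stopped when the hypotheses fail, is
a non-negative supermartingale. If it starts below $e^{-\lambda\xi/2}$, then it
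reaches $1$ with probability at most $e^{-\lambda\xi/2}=e^{-1/(2\xi)}$.

There are at most $5n^{3/2}$ choices for $z$ and $m_1$, and
$1/\xi\ge n^b\ge\Lambda(n)^{16}$. A union bound completes the proof of
Lemma~\ref{lem:barrier}.\qed

\section{The product rule}\label{sec:prod}
Again we start with an informal picture. Suppose that a proportion $a$ of the
vertices lie in components of size about $k$. Before $\tb$, an edge between two
such components is usually accepted only if \emph{both} ends of its rival are in
large components. These components therefore evolve on the time scale
$1/(ka^3)$, and there is no extra wait. After $\tb$, \emph{one} end of the rival
in the giant is enough. With a giant of density about $a$, the time scale becomes
$1/(ka^2)$. This change is what breaks Widom's relation.

\subsection{The critical tail and the susceptibility}
In this subsection $\eps$ stands for $\tb-t$. We first show that a fixed
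proportion of the mass is left behind at every scale.

\begin{lemma}\label{lem:upper}
There is a $\theta>0$ such that $\pi(z)=O(z^{-\theta})$.
\end{lemma}
\begin{proof}
Fix $z\ge2$. Write $\bar x=\min\{x/z,1\}$ and
$\Phi=\Phi(z)=\E_{\tb}\bar X^{1/3}$. We shall find an absolute constant $c_0>0$
such that
\begin{equation}\label{eq:left}
 \E_{\tb}\bigl[\bar X^{1/3}e^{-X/z}\bigr]\ge c_0\Phi.
\end{equation}
This suffices. Indeed, choose $M\ge1$ with $e^{-M}\le c_0/2$. Then
$\E_{\tb}[\bar X^{1/3};\,X\le Mz]\ge c_0\Phi/2$. On the event $X\le Mz$,
replacing $z$ by $8Mz$ at least halves $\bar X^{1/3}$. So
$\Phi(8Mz)\le(1-c_0/4)\Phi(z)$, and the lemma follows since $\pi(z)\le\Phi(z)$.

If $\pi(z)\le\Phi/2$, then the event $X<z$ contributes at least $\Phi/(2e)$ to
the left-hand side of~\eqref{eq:left}. So assume that $\pi(z)>\Phi/2$, and choose
$t_0<\tb$ with $T_{t_0}(z)=\Phi/4$. By~\eqref{eq:tail} we have
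$z(\tb-t_0)\le320\Phi^{-3}$. Hence the function
$r(t)=16\Phi^2z^{2/3}\eps^{-1/3}$ satisfies
\begin{equation}\label{eq:intr}
 \int_{t_0}^{\tb}r(t)\dd t\le C_0:=24\cdot320^{2/3}.
\end{equation}

Let $0<w\le1$. If $XY\ge z^2w$ and $X\le Y$, then $Y\ge zw/\bar X$. Taking
$w=\bar x\bar y$ and using~\eqref{eq:tail}, we get
\[
 h_t(x,y)\le\Pr_t(XY\ge z^2w)\le2\,\E_tT_t(zw/\bar X)
 \le4\Phi\,(\eps z\bar x\bar y)^{-1/3}.
\]
Since $\E_t\bar Y^{2/3}\le\Phi$, it follows that for all $x\ge1$,
\begin{equation}\label{eq:rate}
 4x\,\E_t\bigl[h_t(x,Y)\bar Y\bigr]\le r(t)\,\frac xz\,\bar x^{-1/3}.
\end{equation}

Let $S(t)=\E_t[\bar X^{1/3};\,X<z]$. We first show that $S(t)$ is of order $\Phi$
at some time. For $F(x)=\bar x$, the difference $F(x+y)-F(x)$ is at most $\bar y$
and vanishes for $x\ge z$. So~\eqref{eq:DE} and~\eqref{eq:rate} give
$\ddt\E_t\bar X\le r(t)S(t)$. On the other hand,
$\E_{t_0}\bar X\le\Phi/4+S(t_0)$ and $\E_{\tb}\bar X>\Phi/2$.
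By~\eqref{eq:intr}, some $t_1\in[t_0,\tb)$ therefore satisfies
\[
 S(t_1)\ge\frac{\Phi}{4(1+C_0)}.
\]

Next we show that a fixed proportion of this mass stays at scale $O(z)$ until
time $\tb$. For $t_1\le t\le\tb$, let
\[
 \lambda(t)=\exp\Bigl(\int_t^{\tb}r(s)\dd s\Bigr)\in[1,e^{C_0}]
 \qquad\text{and}\qquad
 F_t(x)=\bar x^{1/3}e^{-\lambda(t)x/z}.
\]
Then $\partial_tF_t(x)=r\lambda F_t(x)x/z$ and
$F_t(x+y)-F_t(x)\ge-\lambda\bar yF_t(x)$. By~\eqref{eq:DE} and~\eqref{eq:rate},
\[
 \ddt\E_tF_t(X)\ge
 r\lambda\,\E_t\Bigl[F_t(X)\,\frac Xz\,\bigl(1-\bar X^{-1/3}\bigr)\Bigr]
 \ge-r\lambda\,\E_tF_t(X).
\]
The last step uses that $(x/z)(1-\bar x^{-1/3})$ is zero for $x\ge z$ and at
least $-1$ for $x<z$. As $\lambda'=-r\lambda$, the function
$e^{-\lambda(t)}\E_tF_t(X)$ is non-decreasing. It is continuous at $\tb$, so the
left-hand side of~\eqref{eq:left} is at least $e^{-2\lambda(t_1)}S(t_1)$. This
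proves~\eqref{eq:left}.
\end{proof}

The other estimates come from a differential inequality for the susceptibility,
in the spirit of Aizenman and Newman~\cite{AN}. Let $X',Y'$ be further
independent copies of $X$. Taking $F(x)=x$ in~\eqref{eq:DE}, and bounding a
minimum by a geometric mean, we find
\begin{equation}\label{eq:chi}
 \chi'(t)=2\,\E_t\min\{XY,X'Y'\}\le2\bigl(\E_t\sqrt X\bigr)^4.
\end{equation}
We shall combine this with the identities
\begin{equation}\label{eq:ints}
 \E_t\sqrt X=\int_0^\infty\frac{T_t(x)}{2\sqrt x}\dd x
 \qquad\text{and}\qquad
 \chi(t)=\int_0^\infty T_t(x)\dd x.
\end{equation}

\begin{lemma}\label{lem:chi}
If $0<\theta<1/3$ and $\pi(x)=O(x^{-\theta})$, then
$\chi(t)\ge c\,\eps^{-(1-\theta)/(1-3\theta)}$.
\end{lemma}
\begin{proof}
Split the first integral in~\eqref{eq:ints} at $s=\chi^{1/(1-\theta)}$. Since
$T_t\le\pi$, this gives
\[
 \E_t\sqrt X\le Cs^{1/2-\theta}+\chi s^{-1/2}\le C\chi^{(1/2-\theta)/(1-\theta)}.
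\]
By~\eqref{eq:chi} we have $\chi'\le C\chi^{1+\kappa}$, where
$\kappa=(1-3\theta)/(1-\theta)$. Since $\chi$ diverges at $\tb$, integration
yields $\chi(t)^{-\kappa}\le C\eps$.
\end{proof}

\begin{lemma}\label{lem:lower}
There are $\Gamma<\infty$ and $0<\theta<1/3$ such that $\chi(t)\le\eps^{-\Gamma}$
for all $t<\tb$, and $\pi(x)\ge cx^{-\theta}$ for all $x\ge1$.
\end{lemma}
\begin{proof}
Put $A=(5/\eps)^{1/3}$. By~\eqref{eq:tail} and~\eqref{eq:ints}, for any
$0<s_1\le s_2$ we have
\begin{equation}\label{eq:split}
 \E_t\sqrt X\le3As_1^{1/6}+(\sqrt{s_2}-\sqrt{s_1})\,T_t(s_1)+\frac\chi{2\sqrt{s_2}}.
\end{equation}
Let $s=(\chi/A)^{3/2}$ and $D=As^{1/6}=\chi s^{-1/2}$, so that $D^4=5\chi/\eps$.
Taking $s_1=s_2=s$ gives $\E_t\sqrt X\le4D$. By~\eqref{eq:chi} it follows that
$\chi'\le\Gamma\chi/\eps$ with $\Gamma=2560$. Since $\chi(0)=1$ and $\tb\le1$, we
get $\chi\le\eps^{-\Gamma}$.

By Lemmas~\ref{lem:upper} and~\ref{lem:chi}, $\eps\chi\to\infty$ as
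$t\nearrow\tb$. Given any $K>1$, consider the first time $t$ at which
$\eps\chi=K$. At this time the derivative of $\eps\chi$ is non-negative, so
$\chi'\ge\chi/\eps=D^4/5$. By~\eqref{eq:chi} this implies $\E_t\sqrt X\ge D/2$.

Now take $s_1=s/24^6$ and $s_2=16s$ in~\eqref{eq:split}. The first and last terms
both equal $D/8$, so
\[
 \pi(s_1)\ge T_t(s_1)\ge\frac D{16\sqrt s}=\frac{\sqrt5}{16}K^{-1/2}.
\]
Moreover $s=K^{3/2}/(\sqrt5\,\eps)$ and $K\le\chi\le\eps^{-\Gamma}$, so
$s_1\ge cK^{3/2+1/\Gamma}$. As $K>1$ was arbitrary, the bound on $\pi$ follows
with $\theta=1/(3+2/\Gamma)$.
\end{proof}

\subsection{Emergence of the giant component}
We now return to the discrete process. For $z\ge1$ let
\begin{equation}\label{eq:u}
 u(z)=\E_{\tb}\min\{X/z,1\}^{1/2}=\frac1{2\sqrt z}\int_0^z\frac{\pi(x)}{\sqrt x}\dd x.
\end{equation}

\begin{lemma}\label{lem:slow}
If $\eps>0$ and $100\,\eps z\,u(z)^2\le1$, then $\rho^+(\tb+\eps)\le2u(z)$.
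\end{lemma}
\begin{proof}
Let $g(x)=\min\{x/z,1\}^{1/2}$, and let $Q_m$ be the value of $\E g(X)$ in
$G(m)$. Then $Q_{\tb n}\pto u=u(z)$, and $L_1(m)\le\max\{nQ_m,z\}$.

Suppose that components of sizes $x\le y$ are joined. Since $g$ is subadditive,
and constant on $[z,\infty)$, we have $x(g(x+y)-g(x))\le zg(x)^2g(y)$. By
concavity, $y(g(x+y)-g(y))\le\frac12zg(x)^2g(y)$. The sizes $x',y'$ at the
rejected edge satisfy $x'y'\ge xy\ge x^2$, so $g(x)\le g(x')+g(y')$. Hence $nQ_m$
increases by at most
\[
 \tfrac32z\,g(x)g(y)\bigl(g(x')+g(y')\bigr).
\]
Summing over the two choices of selected edge, the conditional expected increase
of $Q_m$ is at most $6zQ_m^3/n$.

Run the process for $\eps n$ steps from step $\tb n$, stopping if $Q_m$ exceeds
$2u$. The total drift is at most $48\eps zu^3+o(1)\le u/2$, and the increments
are $O(z/n)$. By the Azuma--Hoeffding inequality, whp $Q_m$ stays below $2u$.
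\end{proof}

In the other direction, an existing giant speeds up Lemma~\ref{lem:merge}.

\begin{lemma}\label{lem:fast}
If $t\ge\tb$, $\rho^-(t)>r>0$ and $\pi(k)>a>0$, then
\[
 \rho^-\Bigl(t+\frac6{kar}\Bigr)\ge\frac a4.
\]
\end{lemma}
\begin{proof}
Let $W$ be the set of vertices of $G(tn)$ in components of size at least $k$, and
write $|W|=wn$. Whp $w\ge a$ and $L_1(tn)\ge rn$; condition on such a graph. At
most $wn/k$ components meet $W$.

Fix a large constant $K$. As long as fewer than $an/2$ vertices are in components
of size at least $K$, at least $wn/2$ vertices of $W$ are in smaller components.
With probability at least $(1-o(1))w^2r/4$, the vertices $v_1,v_2$ are two of
these, lying in different components, and $v_3$ is in the largest component. In
this case $c_1c_2<K^2<rn\le c_3c_4$, so $v_1v_2$ is added, and the number of
components meeting $W$ drops.

Over $5n/(kar)$ steps the corresponding binomial variable has mean at least
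$(5/4-o(1))wn/k$. So by then, whp at least $an/2$ vertices are in components of
size at least $K$. By Lemma~\ref{lem:merge}, whp $L_1\ge an/4$ after another
$\lceil40n/(Ka^3)\rceil$ steps. For large $K$ this is fewer than $n/(kar)$ steps.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $0<\theta<1/3$. The following hold for small $\eps>0$.
\begin{enumerate}
\item[(i)] If $\pi(x)=O(x^{-\theta})$, then
$\rho^+(\tb+\eps)\le C\eps^{\theta/(1-2\theta)}$.
\item[(ii)] If $\pi(x)=\Omega(x^{-\theta})$, then
$\rho^-(\tb+\eps)\ge c\,\eps^{\theta/(1-2\theta)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case~(i) we have $u(z)=O(z^{-\theta})$ by~\eqref{eq:u}. Apply
Lemma~\ref{lem:slow} with $z$ a small constant multiple of
$\eps^{-1/(1-2\theta)}$.

In case~(ii), choose $c>0$ such that $a_i=c2^{-\theta i}<\pi(2^i)$ for all
$i\ge0$, and let
\[
 \sigma_i=\inf\{\eps\ge0:\rho^-(\tb+\eps)\ge a_i/4\}.
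\]
Lemma~\ref{lem:merge} gives $\sigma_i\le5/(2^ia_i^3)$, which tends to $0$ because
$\theta<1/3$. Lemma~\ref{lem:fast} with $k=2^i$, $a=a_i$ and $r=a_{i+1}/5$ gives
\[
 \sigma_i\le\sigma_{i+1}+\frac{30}{2^ia_ia_{i+1}}.
\]
Summing, $\sigma_i\le C2^{-(1-2\theta)i}$. Now take the least $i$ for which this
bound is smaller than $\eps$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:prod} and~\ref{thm:scaling}}
\begin{proof}[Proof of Theorem~\ref{thm:prod}]
Lemmas~\ref{lem:upper} and~\ref{lem:lower} bound $\pi$ above and below by powers
with exponents in $(0,1/3)$. Since $\theta\mapsto\theta/(1-2\theta)$ maps
$(0,1/3)$ onto $(0,1)$, Lemma~\ref{lem:transfer} gives the bounds on $\rho^\pm$.
The bounds on $\chi$ come from Lemmas~\ref{lem:chi} and~\ref{lem:lower}. All
constant factors can be absorbed by changing the exponents slightly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
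Suppose first that $\delta$ exists. By Theorem~\ref{thm:prod}, $\theta=1/\delta$
lies in $(0,1/3)$. Applying Lemma~\ref{lem:transfer} with exponents arbitrarily
close to $\theta$ shows that $\beta$ exists and equals $\theta/(1-2\theta)$. In
other words, $\delta=2+1/\beta$. Lemma~\ref{lem:chi} similarly gives the bound on
$\chi$, because $(1-\theta)/(1-3\theta)=(1+\beta)/(1-\beta)$.

Conversely, suppose that $\beta$ exists. Then $0<\beta<1$, so
$\theta=\beta/(1+2\beta)$ lies in $(0,1/3)$. Fix $\eta>0$. For large real $k$ put
$\eps=k^{-(1-2\theta)}$. Then $\rho^\pm(\tb+\eps)$ and $\rho^\pm(\tb+2\eps)$ are
all $k^{-\theta+o(1)}$.

If $\pi(k)>k^{-\theta+\eta}$, then Lemma~\ref{lem:fast} with $t=\tb+\eps$,
$a=k^{-\theta+\eta}$ and $r=k^{-\theta-\eta/2}$ gives
$\rho^-(\tb+2\eps)\ge k^{-\theta+\eta}/4$. If $u(k)\le k^{-\theta-\eta}$, then
Lemma~\ref{lem:slow} gives $\rho^+(\tb+\eps)\le2k^{-\theta-\eta}$. Both are
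impossible for large $k$, so
\[
 \pi(k)\le k^{-\theta+o(1)}\qquad\text{and}\qquad u(k)\ge k^{-\theta-o(1)}.
\]
Finally, let $z=k^{1+\eta}$ and split the integral in~\eqref{eq:u} at $k$. This
gives
\[
 z^{-\theta-o(1)}\le u(z)\le z^{-1/2}k^{1/2-\theta+o(1)}+\pi(k)
 =z^{-\theta}k^{-\eta(1/2-\theta)+o(1)}+\pi(k).
\]
The first term on the right is negligible, so
$\pi(k)\ge k^{-\theta(1+\eta)-o(1)}$. Since $\eta$ was arbitrary, $\delta$ exists
and equals $1/\theta$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ADS} D.~Achlioptas, R.M.~D'Souza and J.~Spencer, Explosive percolation
in random networks, \emph{Science} \textbf{323} (2009), 1453--1455.

\bibitem{AN} M.~Aizenman and C.M.~Newman, Tree graph inequalities and critical
behavior in percolation models, \emph{J. Stat. Phys.} \textbf{36} (1984),
107--143.

\bibitem{BBW} S.~Bhamidi, A.~Budhiraja and X.~Wang, The augmented multiplicative
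coalescent, bounded size rules and critical dynamics of random graphs,
\emph{Probab. Theory Related Fields} \textbf{160} (2014), 733--796.

\bibitem{BFL} T.~Bohman, A.~Frieze and E.~Lubetzky, Random triangle removal,
\emph{Adv. Math.} \textbf{280} (2015), 379--438.

\bibitem{dCDGM} R.A.~da~Costa, S.N.~Dorogovtsev, A.V.~Goltsev and J.F.F.~Mendes,
Explosive percolation transition is actually continuous, \emph{Phys. Rev. Lett.}
\textbf{105} (2010), 255701.

\bibitem{GCBSP} P.~Grassberger, C.~Christensen, G.~Bizhani, S.-W.~Son and
M.~Paczuski, Explosive percolation is continuous, but with unusual finite size
behavior, \emph{Phys. Rev. Lett.} \textbf{106} (2011), 225701.

\bibitem{SH} M.K.~Hassan and M.M.H.~Sabbir, Product-sum universality and
Rushbrooke inequality in explosive percolation, arXiv:1710.08043.

\bibitem{HD} B.~Hoagland and R.~Durrett, Critical behavior of two-choice rules: a
class of Achlioptas processes, arXiv:2305.05837.

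\bibitem{JS} S.~Janson and J.~Spencer, Phase transitions for modified
Erd\H os--R\'enyi processes, \emph{Ark. Mat.} \textbf{50} (2012), 305--329.

\bibitem{Kesten} H.~Kesten, Scaling relations for 2D-percolation,
\emph{Comm. Math. Phys.} \textbf{109} (1987), 109--156.

\bibitem{KZ} H.~Kesten and Y.~Zhang, Strict inequalities for some critical
exponents in two-dimensional percolation, \emph{J. Stat. Phys.} \textbf{46}
(1987), 1031--1055.

\bibitem{LWD} M.~Li, J.~Wang and Y.~Deng, Explosive percolation in finite
dimensions, arXiv:2407.10492.

\bibitem{RWcont} O.~Riordan and L.~Warnke, Achlioptas process phase transitions
are continuous, \emph{Ann. Appl. Probab.} \textbf{22} (2012), 1450--1464.

\bibitem{RWsub} O.~Riordan and L.~Warnke, The evolution of subcritical Achlioptas
processes, \emph{Random Structures Algorithms} \textbf{47} (2015), 174--203;
arXiv:1204.5068.

\bibitem{RWde} O.~Riordan and L.~Warnke, Convergence of Achlioptas processes via
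differential equations with unique solutions, \emph{Combin. Probab. Comput.}
\textbf{25} (2016), 154--171; arXiv:1111.6179.

\bibitem{RWbsr} O.~Riordan and L.~Warnke, The phase transition in bounded-size
Achlioptas processes, arXiv:1704.08714.

\bibitem{SW} J.~Spencer and N.~Wormald, Birth control for giants,
\emph{Combinatorica} \textbf{27} (2007), 587--628.
\end{thebibliography}

\end{document}
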